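\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,esint,a4wide}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\LL}{\mathbb L}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sp}{\mathbb S}
\newcommand{\QQ}{\mathscr Q}
\newcommand{\XX}{\mathcal X}
\newcommand{\NN}{\mathcal N}
\newcommand{\UU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathbf i}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diw}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\spn}{span}
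\DeclareMathOperator*{\essinf}{ess\,inf}
\renewcommand{\d}{\,\mathrm d}

\title[The sharp H\"older exponent for generic regularity]{The sharp H\"older exponent for generic regularity in the classical obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the classical obstacle problem in $\R^n$ with $C^{0,\alpha}$ coefficients, generic regularity of the free boundary holds if $\alpha>1-2/n$ and fails if $\alpha<1-2/n$. More precisely, after almost every smooth perturbation of the data the singular set has dimension at most $n-2-n\alpha$, and it is empty if this number is negative. If it is positive, there are open sets of data whose singular sets have dimension arbitrarily close to it. The main tool is a quasi-monotonicity formula for the difference of two solutions which need not be ordered.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

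Caffarelli's description of the free boundary in the classical obstacle problem is now known to hold for coefficients that are only H\"older continuous \cite{AF}. It leaves room for a singular set of the same dimension as the regular one, and large singular sets do occur \cite{S77}. For smooth data, Schaeffer \cite{S74} conjectured that a generic perturbation removes all singular points. In this paper we determine, in every dimension, the H\"older exponent at which this statement turns from false to true.

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded Lipschitz domain, let $\alpha\in(0,1)$, and let $u$ be the minimizer of
\begin{equation}\label{e:energy}
\int_\Omega\big(\langle\A\nabla v,\nabla v\rangle+2fv\big)\d x
\quad\text{on}\quad
\{v\in W^{1,2}(\Omega):\ v\ge0,\ v=g\text{ on }\partial\Omega\}.
\end{equation}
The data $(\A,f,g)$ are always assumed to satisfy
\begin{itemize}
\item[(H1)] $\A\in C^{0,\alpha}(\overline\Omega;\R^{n\times n})$ is symmetric and uniformly positive definite;
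\item[(H2)] $f\in C^{0,\alpha}(\overline\Omega)$ and $\min f>0$;
\item[(H3)] $g\in H^{1/2}(\partial\Omega)$ and $g\ge0$.
\end{itemize}
For the Laplacian, (H2) corresponds to an obstacle $\psi$ of class $C^{2,\alpha}$, with $f=-\Delta\psi$. The free boundary $\partial\{u>0\}\cap\Omega$ is the disjoint union of a set $\Reg(u)$, which is locally a $C^{1,\beta}$ hypersurface for some $\beta>0$, and of the set $\Sing(u)$ of points at which the blow up is a quadratic polynomial.

Let $\TT=(-1,1)^{\mathbb N}$, with the product topology and the product $\PP$ of the uniform probability measures. For $\tau\in\TT$ let $u_\tau$ be the solution with data $(\A,f_\tau,g_\tau)$, where
\[
f_\tau=f-\sum_j\tau_j\varphi_j,\qquad g_\tau=g+\sum_j\tau_j\gamma_j .
\]
We perturb either the right hand side or the boundary values:
\begin{itemize}
\item[(P1)] $\gamma_j=0$, $0\le\varphi_j\in C_c^\infty(\Omega)$, $\sum_j\|\varphi_j\|_{C^{0,\alpha}}<\min f$, and for every open $O\subset\Omega$ the $\varphi_j$ supported in $O$ span a dense subspace of $L^2(O)$;
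\item[(P2)] $\A$ is Lipschitz, $\varphi_j=0$, $0\le\gamma_j\in C^\infty(\R^n)$, $\sum_j\|\gamma_j\|_{C^1(\overline\Omega)}<\essinf g$, and the $\gamma_j$ span a dense subspace of $H^{1/2}(\partial\Omega)$.
\end{itemize}
One may take small multiples of bump functions on rational balls, and make all the perturbations as small as desired in $C^\infty$.

\begin{theorem}\label{t:generic}
Assume (H1)--(H3) and either (P1) or (P2). For $\PP$-a.e.\ $\tau$ the blow up of $u_\tau$ at every singular point has rank one, and
\begin{itemize}
\item[(i)] if $\alpha>1-\frac2n$, then $\Sing(u_\tau)=\emptyset$;
\item[(ii)] if $\alpha\le1-\frac2n$, then $\Sing(u_\tau)$ has $\sigma$-finite $\mathcal H^{n-2-n\alpha}$ measure.
\end{itemize}
\end{theorem}

Neither the threshold nor the dimension can be improved, even if all the data are perturbed at once and the perturbations are as rough as the data.

\begin{theorem}\label{t:persistent}
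Let $n\ge3$, $0<\alpha<1-\frac2n$, $0<s<n-2-n\alpha$ and $\Omega=B_1$. There are a function $f$, arbitrarily close to $1$ in $C^{0,\alpha}$, a positive Lipschitz function $g$, and a neighborhood of $(\Id,f,g)$ in $C^{0,\alpha}\times C^{0,\alpha}\times H^{1/2}$, such that for all data in this neighborhood
\[
\dim_{\mathcal H}\Sing(u)\ge s .
\]
\end{theorem}

\begin{corollary}\label{c:threshold}
Fix $\Omega$, $\A$ and $g$, with $\essinf g>0$. If $\alpha>1-\frac2n$, the functions $f$ for which $\Sing(u)=\emptyset$ are open and dense among the positive functions in $C^{0,\alpha}(\overline\Omega)$. If $\alpha<1-\frac2n$, they fail to be dense for the Laplacian in a ball and a suitable $g$.
\end{corollary}

At the exponent $\alpha=1-\frac2n$ the generic singular set is at most countable, and we do not decide whether it is empty. Smooth data satisfy the hypothesis of Theorem~\ref{t:generic}(i) for every $n$, so Schaeffer's statement holds for them in all dimensions.

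The decomposition of the free boundary is due to Caffarelli \cite{C77,C98}. It was extended to Lipschitz coefficients in \cite{FGS}, to Sobolev coefficients in \cite{Ge,FGeS}, and to H\"older coefficients by Andreucci and Focardi \cite{AF}, through versions of the formulas of Weiss \cite{We} and Monneau \cite{Mo}. For the Laplacian with regular right hand side, Schaeffer's conjecture was proved by Monneau \cite{Mo} for $n=2$, by Figalli, Ros-Oton and Serra \cite{FRS} for $n\le4$, and recently by Kim \cite{Kim} for $n=5$. In higher dimensions \cite{FRS} gives $\mathcal H^{n-4}(\Sing(u))=0$ generically. These results hold for almost every member of any strictly monotone one-parameter family, and Theorem~\ref{t:generic} makes no assertion about such families. Above dimension two their proofs use higher order expansions at singular points \cite{FS,FRS,FZ}, which are not available under (H1) and (H2). We know of no earlier example of singular points that persist on an open set of data satisfying (H1)--(H3).

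The exponent has a simple explanation. Near a singular point of rank one the coincidence set is a thin layer, whose thickness behaves like a $C^{1,\alpha}$ function of $n-1$ variables. At small scales a smooth perturbation adds an affine function to it. A singular point appears over a given cube of side $r$ only if the value of that affine function is tuned to precision $r^{1+\alpha}$, and its gradient to precision $r^\alpha$. This has probability about $r^{1+n\alpha}$, and there are about $r^{1-n}$ cubes.

The obstacle to making this count rigorous is that solutions in a family with several parameters are not ordered. Their difference solves a linear equation with a nonnegative potential, concentrated near a hyperplane, of which nothing else is known. We bound its order of vanishing by an indefinite quadratic functional that is quasi-monotone whatever the potential is (Theorem~\ref{t:mono}). We also need an expansion with error $O(|x|^{2+\alpha})$ at every singular point of rank one (Proposition~\ref{p:expansion}). For the Laplacian with constant right hand side this follows from the work of Figalli and Serra \cite{FS} and the frequency gap of Franceschini and Savin \cite{FrSa}. Our proof uses no frequency function. It tests the equation against explicit homogeneous functions, an idea found in \cite{FRS,FrSa}. The example of Theorem~\ref{t:persistent} draws on Whitney's counterexample to Sard's theorem \cite{Wh}, and is related to the functions with large sets of tangent planes of \cite{Bu} and to the blenders of \cite{BD}.

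Section~\ref{s:prel} contains known facts and the linearization of the problem. The quasi-monotonicity formulas are proved in Section~\ref{s:mono}, Theorem~\ref{t:generic} in Section~\ref{s:fb}, and Theorem~\ref{t:persistent} and Corollary~\ref{c:threshold} in Section~\ref{s:example}.

\section{Preliminaries}\label{s:prel}

\subsection{Notation and known results}
We write $x=(x',x_n)$, $\Pi=\{x_n=0\}$, $\Sp=\partial B_1$ and $t^\pm=\max\{\pm t,0\}$. The surface measure on $\Pi$ is $\delta_\Pi$, and balls of $\R^{n-1}$ are denoted by $B'_r$. We set $L=\diw(\A\nabla\,\cdot\,)$, $\Lambda_u=\{u=0\}$ and $\Gamma_u=\partial\Lambda_u\cap\Omega$. Standard linear estimates \cite[Chapter 8]{GT} are used freely.

The minimizer $u$ of \eqref{e:energy} depends continuously in $W^{1,2}$ on the data, and it is the smallest nonnegative $v\in W^{1,2}(\Omega)$ with trace $g$ and $Lv\le f$ (see \cite{KS}). If $\essinf g>0$, comparison with the solution of $Lv=\max f$, $v=\essinf g$ on $\partial\Omega$, shows that $\Lambda_u$ is compact in $\Omega$. In particular, under (P2) all the sets $\Lambda_{u_\tau}$ lie in one compact subset of $\Omega$. We take the following facts from \cite[Section 2, Theorem 1.1 and its proof]{AF}; see also \cite{BH} and \cite[Section 4]{FGS}.
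\begin{itemize}
\item[(F1)] $u\in C^{1,\alpha}_{\rm loc}(\Omega)$ and $Lu=f\chi_{\{u>0\}}$.
\item[(F2)] If $x\in\Gamma_u$, then $u(x+y)\le C|y|^2$ and $|\nabla u(x+y)|\le C|y|$ for small $y$.
\item[(F3)] If $x\in\Reg(u)$, the blow ups at $x$ have the form $\frac12(\langle\nu,y\rangle^+)^2$. If $x\in\Sing(u)$, then $u(x+y)=p_x(y)+o(|y|^2)$ for a quadratic form $p_x\ge0$ with $\operatorname{tr}(\A(x)D^2p_x)=f(x)$.
\end{itemize}
The \emph{rank} of a singular point $x$ is the rank of $D^2p_x$.

\subsection{Differences of solutions}
Let $O$ be open and let $K\cap O$ be relatively closed. We call $w\in W^{1,2}(O)$ \emph{$K$-admissible} if
\[
Lw=0\ \text{ in }O\setminus K,\qquad Lw^+\ge0\ \text{ and }\ Lw^-\ge0\ \text{ in }O .
\]
Then $|w|$ is a subsolution and $Lw$ is a measure supported in $K$. For $O=B_1$ we have
\begin{equation}\label{e:adm}
\|w\|_{W^{1,2}(B_{1/2})}+|Lw|(B_{1/2})\le C\|w\|_{L^2(B_1)},\qquad
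\int\langle\A\nabla w,\nabla(\zeta w)\rangle\d x\le0
\end{equation}
for every Lipschitz $\zeta\ge0$ with compact support.

There are two examples. The first is the difference $w=v-u$ of two solutions with the same $\A$ and $f$ in $O$, with $K=\Lambda_u\cup\Lambda_v$; here $wLw\ge0$ by (F1). The second is any element of the linear space
\[
\NN(O,K)=\{w\in W^{1,2}(O):\ Lw=0\text{ in }O\setminus K,\ \ \zeta w\in W^{1,2}_0(O\setminus K)\ \ \forall\zeta\in C_c^\infty(O)\}.
\]
In both cases admissibility follows by testing the equation with $\zeta\min\{w^\pm/t,1\}$ and letting $t\downarrow0$.

\subsection{Linearization}
Assume (P1) or (P2). For a finitely supported sequence $\xi$ let $\varphi_\xi=\sum\xi_j\varphi_j$ and $\gamma_\xi=\sum\xi_j\gamma_j$. Given $\tau^0\in\TT$, put $U=\{u_{\tau^0}>0\}$, $\Lambda=\Lambda_{u_{\tau^0}}$ and
\[
\mathcal V=\{v\in W^{1,2}(\Omega):\ \zeta v\in W_0^{1,2}(U)\ \ \forall\zeta\in C_c^\infty(\Omega)\}.
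\]
By Hardy's inequality $\mathcal V\cap W_0^{1,2}(\Omega)=W^{1,2}_0(U)$. Let $h_\xi$ be the unique element of $\mathcal V$ with trace $\gamma_\xi$ such that $Lh_\xi=-\varphi_\xi$ in $U$. The next lemma is a variant of Mignot's differentiability theorem \cite{Mi}.

\begin{lemma}\label{l:lin}
For $\PP$-a.e.\ $\tau^0$ the following holds for every $J\in\mathbb N$:
\[
\|u_{\tau+\xi}-u_\tau-h_\xi\|_{L^2(\Omega)}=o(|\xi|)\qquad\text{as }\tau\to\tau^0\text{ in }\TT\text{ and }\xi\to0\text{ in }\R^J.
\]
\end{lemma}

We call such a $\tau^0$ \emph{good}.

\begin{proof}
Let $\mathbf e_j$ be the $j$-th unit sequence and $D_t(\tau)=(u_{\tau+t\mathbf e_j}-u_\tau)/t$. These quotients are bounded in $W^{1,2}(\Omega)$. Indeed, test the difference of the two equations with $D_t$ under (P1), and with $D_t-\zeta\gamma_j$ under (P2), where $\zeta=1$ near $\partial\Omega$ and $\zeta=0$ on all the coincidence sets.

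Since $u_\tau$ is the smallest supersolution, $u_\tau(x)$ is convex in $\tau$. So $D_t(\tau)$ is nondecreasing in $t$, and it has one-sided limits in $L^2$ at $t=0$. They agree if the convex function $t\mapsto\int_\Omega u_{\tau+t\mathbf e_j}$ is differentiable at $0$. By Fubini's theorem this happens for all $j$ at a.e.\ $\tau^0$.

For $t<0$ we have $0\le u_{\tau^0+t\mathbf e_j}\le u_{\tau^0}$. Thus $D_t(\tau^0)$ is continuous and vanishes on $\Lambda$, so it lies in $\mathcal V$. On a compact subset of $U$ it solves $LD_t=-\varphi_j$ for small $t$. Hence the common limit is $h_{\mathbf e_j}$.

Finally, $D_{-\delta}(\tau)\le D_t(\tau)\le D_\delta(\tau)$ for $0<|t|\le\delta$, and $D_{\pm\delta}(\tau)$ is continuous in $\tau$. Therefore $D_t(\tau)\to h_{\mathbf e_j}$ in $L^2$ as $(\tau,t)\to(\tau^0,0)$. The lemma follows by changing one coordinate at a time.
\end{proof}

Our perturbations produce all local solutions of the linearized problem, up to a small error. Under (P2) this is a Runge property, proved by duality as in \cite{Lax}.

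\begin{lemma}\label{l:runge}
Let $x_0\in\Gamma_{u_{\tau^0}}$. There is $\vartheta\in(0,\frac14)$ such that, for all small $\rho$, every $h\in\NN(B_\rho(x_0),\Lambda)$ is a limit in $L^2(B_{\vartheta\rho}(x_0))$ of functions $h_\xi$ with $\varphi_\xi=0$ on $B_{\rho/2}(x_0)$.
\end{lemma}

\begin{proof}
Let $x_0=0$, and let $\zeta\in C_c^\infty(B_\rho)$ equal $1$ near $\overline B_{\rho/2}$.

Assume (P1). The function $\zeta h\in W_0^{1,2}(U)$ solves
\[
L(\zeta h)=\diw(h\A\nabla\zeta)+\langle\A\nabla h,\nabla\zeta\rangle\quad\text{in }U.
\]
The right hand side belongs to $W^{-1,2}(\Omega)$ and has compact support in $B_\rho\setminus\overline B_{\rho/2}$. It is therefore a limit in $W^{-1,2}(\Omega)$ of functions $-\varphi_\xi$ supported in that annulus, and then $h_\xi\to\zeta h$ in $W^{1,2}$.

Assume (P2). Let $F\in L^2(B_{\vartheta\rho})$ be orthogonal to every $h_\xi$. We must show that $\int Fh=0$. Let $z\in W_0^{1,2}(U)$ solve $-Lz=F$ in $U$. The functional $v\mapsto\int\langle\A\nabla z,\nabla v\rangle-\int Fv$ on $\mathcal V$ depends only on the trace of $v$, and it vanishes at every $h_\xi$. Hence it is zero. So, if we extend $z$ by zero and $\A$ as a Lipschitz field, then $Lz=0$ near $\partial\Omega$. By unique continuation \cite{GL}, $z$ vanishes on every component of $U\setminus\overline B_{\vartheta\rho}$ whose closure meets $\partial\Omega$.

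Let $D$ be any other component, and $u=u_{\tau^0}$. As $\partial D\subset\Lambda\cup\partial B_{\vartheta\rho}$, the maximum principle and (F2) give $u\le C\vartheta^2\rho^2$ in $D$. Suppose that $y\in D$ and $\rho/2\le|y|\le\rho$. Since $\A$ is Lipschitz, $u-c|x-y|^2$ is a subsolution in $D\cap B_{\rho/4}(y)$ for some $c>0$ depending on the data. It is positive at $y$ and nonpositive on $\Lambda$, so $\sup_Du\ge c\rho^2/16$. This is impossible if $\vartheta$ is small. Thus $z=0$ a.e.\ in $B_\rho\setminus B_{\rho/2}$, and
\[
\int Fh=\int\langle\A\nabla z,\nabla(\zeta h)\rangle=\int\langle\A\nabla(\zeta z),\nabla h\rangle=0 .\qedhere
\]
\end{proof}

\section{Quasi-monotonicity formulas}\label{s:mono}

If $w$ is $\Pi$-admissible for the Laplacian, then formally $(w-\phi)\Delta w\ge0$ for every $\phi$ that vanishes on $\Pi$. We use this freedom to reverse the sign of the lowest spherical modes of $w$. The result is a monotone quantity which is negative on functions of low homogeneity.

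\subsection{A differential inequality for the Laplacian}
Let $\lambda\in\{1,2\}$ and $\kappa=2\lambda+n-2$. In this section $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(\Sp)$, and
\[
q(V,V^*)=\int_\Sp\big(\langle\nabla_\Sp V,\nabla_\Sp V^*\rangle-\lambda(\lambda+n-2)VV^*\big),\qquad q(V)=q(V,V).
\]
Let $\phi_*=|x_n|-c_*x_n^2$, with $c_*$ chosen so that $\phi_*$ is orthogonal to $x_n^2-\frac1n$ on $\Sp$. By symmetry $\phi_*$ is orthogonal to all spherical harmonics of degree two. Consider the spaces of functions on $\Sp$
\[
X_1=\spn\{|x_n|,\ x_n\},\qquad X_2=\spn\{\phi_*,\ x_n,\ |x_n|x_i,\ x_nx_i:\ i<n\},
\]
and let $\pi$ be the orthogonal projection onto $X_\lambda$. Note that $|\phi|\le C\|\phi\|\,|x_n|$ for $\phi\in X_\lambda$.

\begin{lemma}\label{l:spectral}
We have $q\le0$ on $X_\lambda$, and $q(V)+\frac{\kappa^2}2\|\pi V\|^2\ge0$ for all $V\in W^{1,2}(\Sp)$.
\end{lemma}

\begin{proof}
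Split functions according to their parities in $x_1,\dots,x_n$. The parity classes are orthogonal for $(\cdot,\cdot)$ and for $q$, and the listed generators of $X_\lambda$ lie in different classes. So we may work in one class at a time.

The generators of degree $\lambda$ have $q=0$, since they are harmonic off $\Pi$ and vanish on $\Pi$. For $\lambda=2$ we have $q(x_n)=q(|x_n|)=-(n+1)\|x_n\|^2$. To treat $\phi_*$, normalize the measure of $\Sp$ to one, and put $m=\int|x_n|$ and $Y=x_n^2-\frac1n$. From $\int|x_n|^{k+2}=\frac{k+1}{n+k}\int|x_n|^k$ we get
\[
(|x_n|,Y)=\frac{(n-1)m}{n(n+1)},\qquad\|Y\|^2=\frac{2(n-1)}{n^2(n+2)},\qquad\frac{c_*}n=\frac{(n+2)m}{2(n+1)} .
\]
Bessel's inequality for $|x_n|$, with respect to $1$ and $Y$, gives $m^2\le\frac{2(n+1)^2}{n^2(3n+5)}$. Since $Y$ is in the kernel of $q$,
\[
q(\phi_*)=q\Big(|x_n|-\frac{c_*}n\Big)=-\frac{n+1}n+\frac{n(n+2)(3n+2)}{2(n+1)^2}\,m^2\le-\frac1{n(3n+5)} .
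\]
This proves the first assertion.

The second needs proof only in the classes that contain a spherical harmonic of degree less than $\lambda$. For $\lambda=2$ and the class of $x_n$ it follows from $n+1\le\kappa^2/2$. In each remaining class $q$ has one negative eigenvalue $-a$, and its least positive eigenvalue is some $b$. Namely,
\[
(a,b)=\begin{cases}(\kappa-1,\kappa+1)&\text{in the class of $|x_n|$ if $\lambda=1$, and of $|x_n|x_i$ if $\lambda=2$},\\
(2\kappa-4,2\kappa+4)&\text{in the class of $\phi_*$ if $\lambda=2$}.\end{cases}
\]
In all cases $\frac1a-\frac1b\ge\frac2{\kappa^2}$. Let $\phi$ be the generator in the class, normalized by $\|\phi\|=1$. It is orthogonal to the kernel of $q$. Denote by subscripts $\mp$ the components in the negative and positive spectral subspaces. From $q(\phi)\le0$ we get $\|\phi_+\|^2\le\frac a{a+b}$, and hence
\[
\frac{\|\phi_-\|^2}a-\frac{\|\phi_+\|^2}b\ge\frac1a-\frac1b\ge\frac2{\kappa^2}.
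\]
As the negative subspace is a line, $\|V_-\|\|\phi_-\|\le|(V,\phi)|+\|V_+\|\|\phi_+\|$. By the Cauchy--Schwarz inequality,
\[
\|V_-\|^2\|\phi_-\|^2\le\Big(\frac2{\kappa^2}+\frac{\|\phi_+\|^2}b\Big)\Big(\frac{\kappa^2}2(V,\phi)^2+b\|V_+\|^2\Big).
\]
The first factor on the right is at most $\|\phi_-\|^2/a$. So $a\|V_-\|^2\le\frac{\kappa^2}2(V,\phi)^2+b\|V_+\|^2$, which gives the claim.
\end{proof}

For a function $v$ on a ball put
\[
\widetilde v(s,\theta)=\e^{-\lambda s}v(\e^s\theta),\qquad Z=\pi\widetilde v,\qquad Y=\widetilde v-Z,\qquad v_k(x)=\e^{\lambda k}v(\e^{-k}x).
\]
With primes denoting derivatives in $s$, define
\begin{equation}\label{e:Q}
\begin{gathered}
Q(s)=(Y',Y)+\frac\kappa2\|Y\|^2-(Z',Z)-\frac\kappa2\|Z\|^2-\frac1\kappa\|Z'\|^2+\frac1\kappa q(Z),\\
\QQ_\lambda(v)=\int_{-2}^{-1}Q(s)\d s .
\end{gathered}
\end{equation}
The quadratic form $\QQ_\lambda$ is bounded on $W^{1,2}(B_{1/2})$. It is weakly upper semicontinuous there, because the term $-\|Z'\|^2$ is concave and the others are weakly continuous.

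\begin{lemma}\label{l:identity}
Let $v$ be smooth and $E(s,\theta)=\e^{(2-\lambda)s}\Delta v(\e^s\theta)$. Then
\[
Q'\ge\tfrac12\|\widetilde v'\|^2+\big(E,\ \widetilde v-2Z-\tfrac2\kappa Z'\big).
\]
\end{lemma}

\begin{proof}
In polar coordinates, $(E,V)=(\widetilde v''+\kappa\widetilde v',V)-q(\widetilde v,V)$ for $V\in W^{1,2}(\Sp)$. Take $V=Y-Z-\frac2\kappa Z'$. Then
\begin{align*}
(E,V)&=(Y''+\kappa Y',Y)-(Z''+\kappa Z',Z+\tfrac2\kappa Z')-q(Y)+q(Z)+\tfrac2\kappa q(Y+Z,Z')\\
&=Q'-\|Y'\|^2-\|Z'\|^2-q\big(Y-\tfrac1\kappa Z'\big)+\tfrac1{\kappa^2}q(Z')+q(Z).
\end{align*}
By Lemma~\ref{l:spectral}, $q(Z)\le0$, $q(Z')\le0$ and $q(Y-\frac1\kappa Z')\ge-\frac12\|Z'\|^2$.
\end{proof}

\subsection{Quasi-monotonicity for variable coefficients}
We say that $(\A,K)$ is \emph{$\eps$-flat down to scale $r$} if, for all $\rho\in[r,1]$,
\[
|\A-\Id|\le\eps\rho^{\alpha/2}\ \text{ in }B_\rho,\qquad K\cap B_\rho\subset\{|x_n|\le\eps\rho^{1+\alpha/2}\}.
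\]

\begin{theorem}[Quasi-monotonicity formula]\label{t:mono}
There are $\eps_0,C_0>0$, depending on $n$ and $\alpha$, with the following property. Let $m\in\mathbb N$ and $\eps\le\eps_0$. If $w$ is $K$-admissible in $B_1$ and $(\A,K)$ is $\eps$-flat down to scale $\e^{-m}$, then
\[
\QQ_\lambda(w_m)\le\QQ_\lambda(w)+C_0\eps\|w\|^2_{L^2(B_1)},\qquad\lambda=1,2 .
\]
\end{theorem}

\begin{proof}
Let $\chi(s)=(1-|s+2|)^+$ and $N=\|w\|_{L^2(B_1)}$. Using flatness at scale $1$ only, we first prove that
\begin{equation}\label{e:onestep}
\QQ_\lambda(w)-\QQ_\lambda(w_1)\ge\frac12\int\chi\|\widetilde w'\|^2\d s-C\eps N^2 .
\end{equation}
For smooth $v$ we have $\QQ_\lambda(v)-\QQ_\lambda(v_1)=\int\chi Q'\d s$. The equations $(Z''+\kappa Z',\phi)=(E,\phi)+q(\widetilde v,\phi)$, $\phi\in X_\lambda$, bound $Z$ in $W^{2,1}(-3,-1)$. Hence
\[
\sup_{[-3,-1]}\big(\|Z\|+\|Z'\|\big)\le CI(v),\qquad I(v):=\|v\|_{W^{1,2}(B_{2/5})}+\|\Delta v\|_{L^1(B_{2/5})} .
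\]
With $\zeta(x)=\chi(\log|x|)|x|^{2-n-2\lambda}$, Lemma~\ref{l:identity} therefore gives
\begin{equation}\label{e:smooth}
\QQ_\lambda(v)-\QQ_\lambda(v_1)\ge\frac12\int\chi\|\widetilde v'\|^2\d s-\int\langle\nabla v,\nabla(\zeta v)\rangle\d x-CI(v)\|x_n\Delta v\|_{L^1(B_{2/5})}.
\end{equation}
Let $z\in W_0^{1,2}(B_{1/2})$ solve $\Delta z=\diw((\Id-\A)\nabla w)$, so that $\|z\|_{W^{1,2}}\le C\eps N$. The function $v=w-z$ satisfies $\Delta v=Lw$ in $B_{1/2}$. This is a measure of mass at most $CN$, supported in $\{|x_n|\le\eps\}$. Apply \eqref{e:smooth} to mollifications of $v$ and pass to the limit. The last term contributes at most $C\eps N^2$. Moreover, by \eqref{e:adm},
\[
\int\langle\nabla v,\nabla(\zeta v)\rangle=\int\langle\A\nabla w,\nabla(\zeta w)\rangle-\int\langle\A\nabla w,\nabla(\zeta z)\rangle\le C\eps N^2 .
\]
Replacing $v$ by $w$ in the remaining terms costs $C\eps N^2$. This proves \eqref{e:onestep}.

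Now apply \eqref{e:onestep} to $w_0,\dots,w_{m-1}$ and add. With $\mathscr D=\int_{-m-1}^{-2}\|\widetilde w'\|^2\d s$ we obtain
\begin{equation}\label{e:sum}
\QQ_\lambda(w)-\QQ_\lambda(w_m)\ge\frac12\mathscr D-C\eps\sum_{k<m}\e^{-k\alpha/2}\|w_k\|_{L^2(B_1)}^2 .
\end{equation}
For $3\le k<m$, the maximum principle and local boundedness for the subsolution $|w_k|$ yield
\[
\|w_k\|^2_{L^2(B_1)}\le C\int_{-k-1}^{-k+1}\|\widetilde w\|^2\d s\le C(N^2+k\mathscr D).
\]
The last step follows by integrating $\widetilde w'$ from the interval $[-3,-2]$. For $k\le2$ the left hand side is at most $CN^2$. So the error in \eqref{e:sum} is at most $C\eps(N^2+\mathscr D)$, and $\mathscr D$ is absorbed if $\eps_0$ is small.
\end{proof}

We shall apply the formula to perturbations of the following functions on $\R^n$:
\[
\XX_1=\spn\{|x_n|,\ x_n\}\ \subset\ \XX_2=\spn\{|x_n|,\ x_n,\ |x_n|x_i,\ x_nx_i:\ i<n\}.
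\]
These spaces have dimensions $2$ and $2n$. We also let $\XX_0$ be the space of affine functions on $\R^n$, and we fix Euclidean norms on $\XX_0$ and $\XX_2$.

\begin{lemma}\label{l:negative}
For $\lambda=1,2$ the form $\QQ_\lambda$ is negative definite on $\XX_\lambda$.
\end{lemma}

\begin{proof}
The generators have different parities, so they are orthogonal for $\QQ_\lambda$. For a generator of degree $\lambda$ we have $Y=0$, $Z'=0$ and $Q=-\frac\kappa2\|Z\|^2$. If $\lambda=2$ and $w$ is a generator of degree one, then $w_1=\e w$. Inequality \eqref{e:onestep} with $\A=\Id$, $K=\Pi$ and $\eps=0$ then gives $(1-\e^2)\QQ_2(w)>0$.
\end{proof}

\subsection{A doubling property}
Near singular points of higher rank the coincidence set has small capacity, and the usual three balls argument suffices. Put $\mathscr H_w(\rho)=(\fint_{B_\rho}w^2)^{1/2}$ and $\lambda_0=1+\frac1{2(n+1)}$.

\begin{lemma}\label{l:doubling}
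There is $\eps_1=\eps_1(n)>0$ with the following property. Let $w$ be $K$-admissible in $B_1$, where $|\A-\Id|\le\eps_1$ and $K\cap B_1$ lies within distance $\eps_1$ of the union of two affine subspaces of dimension $n-2$. If $\mathscr H_w(1)<2^{\lambda_0}\mathscr H_w(\frac12)$, then $\mathscr H_w(\frac12)<2^{\lambda_0}\mathscr H_w(\frac14)$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $\eps_1\to0$ and $\mathscr H_w(\frac12)=1$. By the Caccioppoli inequality a subsequence converges weakly in $W^{1,2}_{\rm loc}(B_1)$. The limit $w$ is harmonic outside a closed set of zero capacity, hence in $B_1$. It satisfies $\mathscr H_w(1)\le2^{\lambda_0}$, $\mathscr H_w(\frac12)=1$ and $\mathscr H_w(\frac14)\le2^{-\lambda_0}$. Since $\mathscr H_w(\rho)^2=\sum a_j\rho^{2j}$ with $a_j\ge0$, we have $\mathscr H_w(\frac12)^2\le\mathscr H_w(1)\mathscr H_w(\frac14)$, with equality only if there is a single term. This forces $\lambda_0$ to be an integer, a contradiction.
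\end{proof}

\section{Free boundary analysis}\label{s:fb}

\subsection{Expansion at singular points of rank one}

\begin{proposition}\label{p:expansion}
If $x_0\in\Sing(u)$ has rank one, then $u(x_0+x)=p_{x_0}(x)+O(|x|^{2+\alpha})$.
\end{proposition}

\begin{proof}
After an affine change of variables, $x_0=0$, $\A(0)=\Id$, $f(0)=1$ and $p_{x_0}=p:=\frac12x_n^2$. Adding a dummy variable if $n=2$, we assume $n\ge3$. Let $\eta=\eta(n)>0$ be small. By (F3) there is $R>0$ such that $\Lambda_u\cap B_R$ lies in the cone $\mathcal C=\{|y_n|\le\eta|y|\}$. Put $\mu=f\chi_{\Lambda_u\cap B_R}$.

\emph{Step 1: reduction to the Laplacian.} Let $G$ be the fundamental solution of $-\Delta$. Let $G_2(x,y)$ be $G(x-y)$ minus its second order Taylor polynomial in $x$ at $x=0$. For $i=0,1$,
\[
|\nabla_y^iG_2(x,y)|\le C\begin{cases}|x|^3|y|^{-n-1-i}&\text{if }|y|\ge2|x|,\\ |x-y|^{2-n-i}+|x|^2|y|^{-n-i}&\text{if }|y|<2|x|.\end{cases}
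\]
We have $|1-f|\le C|y|^\alpha$ and, by (F2), $|(\Id-\A)\nabla u|\le C|y|^{1+\alpha}$. As $0<\alpha<1$, it follows that
\[
z(x)=\int_{B_R}\Big(G_2(x,y)(1-f)+\langle\nabla_yG_2(x,y),(\Id-\A)\nabla u\rangle\Big)\d y=O(|x|^{2+\alpha}).
\]
By (F1) and (F3), the function $v=u-p-z$ satisfies, in $B_R$,
\begin{equation}\label{e:v}
\Delta v=-\mu,\qquad v=o(|x|^2),\qquad v\ge-C|x|^{2+\alpha}\ \text{ on }\Pi,\qquad v\le C|x|^{2+\alpha}\ \text{ on }\Lambda_u .
\end{equation}

\emph{Step 2: a representation formula.} For even $j$ let $Y_j$ be the spherical harmonic of degree $j$ that depends only on $x_n$ and equals $1$ on $\Sp\cap\Pi$. With $t=|y|$,
\begin{equation}\label{e:layer}
\int_\Sp G(\theta-y)Y_j(\theta)\d\theta=\frac{\min\{t^j,t^{2-n-j}\}}{2j+n-2}\,Y_j(y/t).
\end{equation}
Since $v-G*\mu$ is harmonic in $B_R$, we have $\int_\Sp(G*\mu)(\rho\theta)Y_2(\theta)\d\theta=O(\rho^2)$. As $Y_2\ge\frac12$ on $\mathcal C\cap\Sp$, formula \eqref{e:layer} bounds this integral from below by $c\rho^2\int_{|y|>\rho}|y|^{-n}\mu$. Hence $\int|y|^{-n}\mu<\infty$. So $\bar v=\int G_2(\cdot,y)\mu(y)\d y$ is well defined, and
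\begin{equation}\label{e:mean}
\fint_{B_\rho}|\bar v|\le C\int\min\{\rho^2|y|^{-n},\rho^3|y|^{-n-1}\}\,\mu(y)\d y=o(\rho^2).
\end{equation}
The harmonic function $v-\bar v$ is therefore $O(|x|^3)$.

\emph{Step 3: decay of $\mu$.} Let $\phi=|x_n|(|x'|^2-\frac{n-1}3x_n^2)$. Then $\Delta\phi=2|x'|^2\delta_\Pi$, and $\phi\ge0$ on $\mathcal C$. Put $b(\rho)=\int_\Sp v(\rho\theta)\phi(\theta)\d\theta$. Green's identity and \eqref{e:v} give
\[
\rho^{n+5}\big(\rho^{-3}b\big)'=-\int_{B_\rho}\phi\mu-2\int_{\Pi\cap B_\rho}|x'|^2v\le C\rho^{n+3+\alpha}.
\]
Integrating from $\rho$ to $R/2$ we find
\begin{equation}\label{e:b}
b(\rho)\ge-C\rho^{2+\alpha}.
\end{equation}
On the other hand, by Step 2,
\begin{equation}\label{e:b2}
b(\rho)=\rho^{2-n}\int k(y/\rho)\mu(y)\d y+O(\rho^3),\qquad k(y)=\int_\Sp G_2(\theta,y)\phi(\theta)\d\theta .
\end{equation}
Expand $\phi=\sum_{j\text{ even}}c_jY_j$ on $\Sp$. Testing the equation for $\phi$ with $Y_j$ gives
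\[
\big(3(n+1)-j(j+n-2)\big)\,c_j\int_\Sp Y_j^2=2\mathcal H^{n-2}(\Sp\cap\Pi).
\]
Thus $c_0,c_2>0$, and $c_j<0$ for $j\ge4$. By \eqref{e:layer}, for $t=|y|\ne1$, and with sums over even $j$,
\[
k(y)=-\sum_{j\le2}\frac{(t^{2-n-j}-t^j)^+}{2j+n-2}\,c_jY_j(y/t)+\sum_{j\ge4}\frac{\min\{t^j,t^{2-n-j}\}}{2j+n-2}\,c_jY_j(y/t).
\]
On $\Pi$ every term is nonpositive, and the term $j=4$ is negative. The function $k$ is continuous away from $0$. Moreover $t^nk\to-\frac{c_2}{n+2}Y_2$ as $t\to0$, and $t^{n+2}k\to\frac{c_4}{n+6}Y_4$ as $t\to\infty$, uniformly in the direction. Hence, if $\eta$ is small,
\[
k(y)\le-c\min\{|y|^{-n},|y|^{-n-2}\}\quad\text{on }\mathcal C .
\]
Together with \eqref{e:b} and \eqref{e:b2}, this gives $\int_{B_\rho}|y|^{-n}\mu\le C\rho^\alpha$.

\emph{Step 4: conclusion.} Summing over dyadic annuli in \eqref{e:mean}, we get $\fint_{B_\rho}|v|\le C\rho^{2+\alpha}$. By \eqref{e:v}, both $-v$ and $(v-C\rho^{2+\alpha})^+$ are subharmonic in $B_\rho$. Hence $|v|\le C\rho^{2+\alpha}$ in $B_{\rho/2}$.
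\end{proof}

\subsection{Separation of singular parameters}
We sort the singular points of the whole family into classes with uniform constants. Let $M\in\mathbb N$. In both definitions below $\tau\in\TT$, $x\in\Omega$ and $\dist(x,\partial\Omega)\ge2/M$.

The class $\cS_M$ consists of the triples $(\tau,x,\nu)$, with $\nu\in\R^n$, such that
\[
\langle\A(x)\nu,\nu\rangle=f_\tau(x),\qquad\big|u_\tau(x+y)-\tfrac12\langle\nu,y\rangle^2\big|\le M|y|^{2+\alpha}\quad\text{for }|y|\le1/M .
\]
The class $\cS'_M$ consists of the triples $(\tau,x,E)$, with $E$ a linear subspace of dimension $n-2$, such that for $|y|\le1/M$
\[
u_\tau(x+y)\le M|y|^2,\qquad\text{and}\qquad u_\tau(x+y)\ge|y|^2/M\ \text{ if }\dist(y,E)>\eps_2|y| .
\]
Here $\eps_2>0$ is a small constant, depending only on $n$ and the ellipticity of $\A$. Both classes are closed, and their last two variables range in compact sets. By Proposition~\ref{p:expansion}, every singular point of rank one occurs in some $\cS_M$. By (F3), every other singular point occurs in some $\cS_M'$.

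We say that $(x,\nu)$ and $(\bar x,\bar\nu)$ are \emph{$r$-close} if
\[
|x-\bar x|\le r,\qquad|\nu-\bar\nu|\le r^\alpha,\qquad|\langle\nu,x-\bar x\rangle|\le r^{1+\alpha}.
\]
A \emph{slice} at $x_0$ is a linear map $\Xi$ from a finite dimensional space to the finitely supported sequences, such that all the functions $\varphi_{\Xi P}$ vanish on a neighborhood of $x_0$.

\begin{proposition}\label{p:separation}
Let $\tau^0$ be good.
\begin{itemize}
\item[(i)] Let $(\tau^0,x_0,\nu_0)\in\cS_M$. There are a slice $\Xi$ at $x_0$ defined on $\XX_2$, a neighborhood $\UU$ of this triple in $\cS_M$, and $\delta_0,C>0$, such that the following holds. If $|P|<2\delta_0$, if $(\tau,x,\nu)$ and $(\tau+\Xi P,\bar x,\bar\nu)$ belong to $\UU$, and if $(x,\nu)$ and $(\bar x,\bar\nu)$ are $r$-close, then
\[
|P|\le Cr^\alpha,\qquad\text{and}\qquad|P|\le Cr^{1+\alpha}\ \text{ if }P\in\XX_1 .
\]
\item[(ii)] Let $(\tau^0,x_0,E_0)\in\cS'_M$, where $x_0\in\Sing(u_{\tau^0})$ has rank at least two. There are a slice $\Xi$ at $x_0$ defined on $\XX_0$, a neighborhood $\UU$ of this triple in $\cS_M'$, and $\delta_0,C>0$, such that the following holds. If $|P|<2\delta_0$, if $(\tau,x,E)$ and $(\tau+\Xi P,\bar x,\bar E)$ belong to $\UU$, and if $|x-\bar x|\le r$, then $|P|\le Cr^{2-\lambda_0}$.
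\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: coordinates.} Call a matrix $\LL$ a frame at $x$ if $\LL\LL^t=\A(x)$. In the coordinates $y\mapsto x+\rho\LL y$ the operator $L$ has coefficients $\Id+O(\rho^\alpha|y|^\alpha)$, and admissibility is preserved. In case (ii) we take $\LL=\A(x)^{1/2}$. In case (i) we take a frame for which $\LL^t\nu$ is orthogonal to $\Pi$, depending continuously on $(x,\nu)$ near $(x_0,\nu_0)$. Let $\LL_0$ be the frame of the base triple, and $O_\rho=x_0+\rho\LL_0B_1$. By Lemma~\ref{l:runge} there is $\vartheta_1\in(0,1)$ such that, for small $\rho$, every element of $\NN(O_\rho,\Lambda)$ is a limit in $L^2(O_{\vartheta_1\rho})$ of functions $h_\xi$ with $\varphi_\xi=0$ on $O_{\vartheta_1\rho}$.

We shall choose a radius $\rho$ and a slice $\Xi$ with $\varphi_{\Xi P}=0$ on $O_{2\rho}$. For $P\neq0$ we then set
\[
\hat h_P(y)=h_{\Xi P}(x_0+\rho\LL_0y),\qquad w(y)=|P|^{-1}(u_{\tau+\Xi P}-u_\tau)(x+\rho\LL y).
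\]
For triples near the base triple, $w$ is $K$-admissible in $B_1$, where $K$ is the union of the two coincidence sets in the variable $y$. Suppose that the triple tends to the base triple, $P\to0$ and $P/|P|\to P_0$. By Lemma~\ref{l:lin} and \eqref{e:adm},
\begin{equation}\label{e:conv}
w\to\hat h_{P_0}\quad\text{in }L^2(B_1)\text{ and weakly in }W^{1,2}(B_{1/2}).
\end{equation}

\emph{Step 2: the slice in case (i).} Work in the coordinates $y\mapsto x_0+\rho_0\LL_0y$, with $\rho_0$ small, and keep the names $\A$, $L$ and $\Lambda$. By the definition of $\cS_M$, the pair $(\A,\Lambda)$ is $\eps$-flat down to every scale, with $\eps=C_M\rho_0^{\alpha/2}$. For small $\delta>0$ the same is true of
\[
K_\delta=(\Lambda\cap\overline B_\delta)\cup(\Pi\setminus B_\delta).
\]
Let $\zeta$ vanish near $\overline B_\delta$ and equal $1$ outside $B_{2\delta}$, with $|\nabla\zeta|\le C/\delta$. For $P\in\XX_2$ let $k_P=\zeta P+z$, with $z\in W_0^{1,2}(B_1\setminus K_\delta)$, solve $Lk_P=0$ in $B_1\setminus K_\delta$. Then $k_P\in\NN(B_1,K_\delta)$, and its restriction to $B_\delta$ belongs to $\NN(B_\delta,\Lambda)$. Since $P$ is harmonic off $\Pi$, the trace inequality gives
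\[
\Big|\int\langle\nabla P,\nabla z\rangle\Big|\le C|P|\int_{\Pi\cap B_\delta}|z|\le C\delta^{1/2}|P|\,\|\nabla z\|_{L^2}.
\]
Testing the equation with $z$, we deduce $\|k_P-P\|_{W^{1,2}(B_1)}\le C(\eps+\delta^{1/2})|P|$. Fix $\delta=\delta(n)$ small. By Lemma~\ref{l:negative} and Theorem~\ref{t:mono}, for small $\rho_0$,
\[
\QQ_\lambda((k_P)_m)\le-c(n)|P|^2\qquad\text{for all }m\in\mathbb N,\ P\in\XX_\lambda,\ \lambda=1,2 .
\]
Fix $m$ with $2\e^{-m}\le\vartheta_1\delta$, and put $\rho=\e^{-m}\rho_0$. Approximate $k_P$ as in Step 1, for $P$ in a basis of $\XX_2$. This gives a slice $\Xi$ for which $\hat h_P-k_P(\e^{-m}\cdot)$ is as small as we wish in $L^2(B_1)$, uniformly for $|P|=1$. The difference is admissible, so it is also small in $W^{1,2}(B_{1/2})$. Thus
\begin{equation}\label{e:seed}
\QQ_\lambda(\hat h_P)\le-3c_1|P|^2,\qquad\|\hat h_P\|^2_{L^2(B_1)}\le C_1|P|^2\qquad\text{for }P\in\XX_\lambda,
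\end{equation}
with $c_1,C_1>0$ \emph{independent of $\rho_0$}.

\emph{Step 3: proof of (i).} Let $0\ne P\in\XX_\lambda$. By \eqref{e:conv}, \eqref{e:seed} and upper semicontinuity, we can choose $\UU$ and $\delta_0$ so small that
\[
\QQ_\lambda(w)\le-2c_1,\qquad\|w\|^2_{L^2(B_1)}\le2C_1 .
\]
We may assume $r<\rho$, since $C$ may depend on $\rho$. As the two pairs are $r$-close, for $r\le t\le\frac1{2M}$ and $|y|\le t$ we have
\begin{equation}\label{e:both}
\big|u_\tau(x+y)-\tfrac12\langle\nu,y\rangle^2\big|+\big|u_{\tau+\Xi P}(x+y)-\tfrac12\langle\nu,y\rangle^2\big|\le C_Mt^{2+\alpha}.
\end{equation}
Hence the pair $(\A,K)$ associated with $w$ is $\eps'$-flat down to scale $r/\rho$, with $\eps'=C'_M\rho_0^{\alpha/2}$. We take $\rho_0$ from the start so small that $\eps'\le\eps_0$ and $2C_0C_1\eps'\le c_1$. Let $k$ be the integer with $\e^{-k-1}<r/\rho\le\e^{-k}$. Theorem~\ref{t:mono}, \eqref{e:adm} and \eqref{e:both} give
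\[
c_1\le-\QQ_\lambda(w_k)\le C\|w_k\|^2_{L^2(B_1)}\le C|P|^{-2}r^{2(2+\alpha-\lambda)} .
\]
The cases $\lambda=2$ and $\lambda=1$ are the two assertions of (i).

\emph{Step 4: proof of (ii).} Use again the coordinates $y\mapsto x_0+\rho_0\LL_0y$. As $\rho_0\to0$, the set $\Lambda\cap\overline B_1$ lies in shrinking neighborhoods of a subspace of dimension $n-2$, by (F3). So there are smooth functions $\zeta$ that vanish near this set and tend to $1$ in $W^{1,2}(B_1)$. For $P\in\XX_0$ let $k_P\in\zeta P+W_0^{1,2}(B_1\setminus\Lambda)$ solve $Lk_P=0$ in $B_1\setminus\Lambda$. The energy estimate shows that $k_P\to P$ in $W^{1,2}(B_1)$.

Affine functions satisfy $\mathscr H_P(t)\le2\mathscr H_P(t/2)$, and $\lambda_0>1$. Take $\rho_0$ small and $\rho=\vartheta_1\rho_0/2$, and approximate $k_P$ as in Step 1. We obtain a slice with $\mathscr H_{\hat h_P}(1)<2^{\lambda_0}\mathscr H_{\hat h_P}(\frac12)$ for all $P\ne0$. By \eqref{e:conv}, if $\UU$ and $\delta_0$ are small, then
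\[
0<c\le\mathscr H_w(1)<2^{\lambda_0}\mathscr H_w(\tfrac12).
\]
Again we may assume $r<\rho$. For $r/\rho\le t\le1$, the set $K\cap B_t$ lies within distance $C\eps_2t$ of the images of $x+E$ and $\bar x+\bar E$, where $C$ depends only on ellipticity. We fix $\eps_2$ by $C\eps_2=\eps_1$. Then Lemma~\ref{l:doubling} can be iterated down to the dyadic radius $t\in[r/\rho,2r/\rho)$. It gives $cr^{\lambda_0}\le\mathscr H_w(t)\le C|P|^{-1}r^2$.
\end{proof}

\subsection{The generic singular set}

\begin{proof}[Proof of Theorem~\ref{t:generic}]
Let $\UU$, $\Xi$ and $\delta_0$ be as in Proposition~\ref{p:separation}. We may assume that $\UU$ is closed, that the functions $\varphi_{\Xi P}$ vanish at all points $x$ occurring in $\UU$, and that the finitely many coordinates moved by $\Xi$ stay away from $\pm1$ on $\UU$. Tile $\R^n$ by closed cubes of diameter $r<1$. Let $N_r(\tau)$ be the number of cubes that contain a point $x$ such that $(\tau,x,\cdot)\in\UU$ for some value of the last variable. This is a Borel function, which we extend by zero outside $\TT$. If $\delta_0$ is small, translation invariance of Lebesgue measure and Fubini's theorem give
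\begin{equation}\label{e:fubini}
\int_\TT N_r\d\PP=\int_\TT\fint_{|P|<\delta_0}N_r(\tau+\Xi P)\d P\d\PP(\tau).
\end{equation}
We estimate the inner integral for fixed $\tau$.

In case (ii), the values of $P$ for which a given cube is counted form a set of diameter at most $Cr^{2-\lambda_0}$ in a space of dimension $n+1$. Hence
\begin{equation}\label{e:count2}
\int_\TT N_r\d\PP\le Cr^{-n+(n+1)(2-\lambda_0)}=Cr^{1/2}.
\end{equation}

In case (i), all the relevant pairs $(x,\nu)$ satisfy $\langle\A(x)\nu,\nu\rangle=f_\tau(x)$, whatever the value of $P$. So for $x$ in a given cube, $\nu$ lies within distance $Cr^\alpha$ of a fixed ellipsoid. Cover this region by $Cr^{-(n-1)\alpha}$ sets of diameter $r^\alpha/2$. Choose a vector $\nu_*$ in each set, and cut the range of $\langle\nu_*,x\rangle$ into $Cr^{-\alpha}$ intervals of length $r^{1+\alpha}/2$. In this way the pairs over one cube fall into $Cr^{-n\alpha}$ groups, and any two pairs in a group are $r$-close.

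By Proposition~\ref{p:separation}(i), the values of $P$ associated with one group form a set of diameter at most $Cr^\alpha$ in $\XX_2$. Its sections parallel to the plane $\XX_1$ have diameter at most $Cr^{1+\alpha}$. Its measure is therefore at most $Cr^{2(1+\alpha)+(2n-2)\alpha}=Cr^{2+2n\alpha}$. Summing over groups and cubes, we get
\begin{equation}\label{e:count1}
\int_\TT N_r\d\PP\le Cr^{-n}\,r^{-n\alpha}\,r^{2+2n\alpha}=Cr^{-(n-2-n\alpha)} .
\end{equation}

Apply Fatou's lemma along $r=2^{-k}$. By \eqref{e:count2}, a.e.\ $\tau$ does not occur in a neighborhood of type (ii). By \eqref{e:count1}, for a neighborhood of type (i) and a.e.\ $\tau$ we have $\liminf r^{n-2-n\alpha}N_r(\tau)<\infty$. So the set of points $x$ occurring with $\tau$ is empty if $n-2-n\alpha<0$, and has finite $\mathcal H^{n-2-n\alpha}$ measure otherwise.

For each $M$, the base triples allowed in Proposition~\ref{p:separation} form a separable metrizable space, so countably many of the neighborhoods $\UU$ cover them. Almost every $\tau$ is good, and for good $\tau$ every singular point of $u_\tau$ occurs in such a triple. The theorem follows.
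\end{proof}

\section{Persistent singularities}\label{s:example}

In this section $d=n-1\ge2$ and $p=\frac12x_n^2$. Given $\alpha$ and $s$ as in Theorem~\ref{t:persistent}, fix $\beta\in(\alpha,1)$ with
\[
s<n-2-n\beta=d(1-\beta)-(1+\beta).
\]
We construct a self-similar function $T$ on $\R^d$, which models the half-thickness of the coincidence set. It is the sum of two terms. The first ensures that, after any smooth perturbation of bounded size, the thickness nearly vanishes to first order on many smaller balls. The second is large and nonnegative. It keeps the two sides of the coincidence set almost decoupled, so that the problem is almost linear at every scale.

\subsection{The right hand side}
By odd reflection, there is a constant $M=M(n)$ with the following property. If $R\in W^{1,2}(B_{1/2})$ is harmonic off $\Pi$, vanishes on $\Pi$ and has $\|R\|_{L^2(B_{1/2})}\le1$, then
\begin{equation}\label{e:ab}
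\big|R-x_nb(x')+|x_n|a(x')\big|\le M|x_n|^3\ \text{ in }B_{1/4},\qquad\|a\|_{C^2(B'_{1/4})}+\|b\|_{C^2(B'_{1/4})}\le M,
\end{equation}
for suitable functions $a$ and $b$.

\begin{lemma}\label{l:cover}
For every small $\theta>0$ there are finitely many points $z_j\in B'_{1/8}$, at mutual distance at least $4\theta$, and affine functions $\ell_j$ on $\R^d$, with the following property. If $\|a\|_{C^2(B'_{1/4})}\le M$, then for at least $\theta^{-s}$ indices $j$
\[
|a+\ell_j|\le C(n)\,\theta^{1+\beta}\quad\text{in }B'_\theta(z_j).
\]
\end{lemma}

\begin{proof}
Let $Q_0\subset B'_{1/8}$ be a fixed closed cube centered at $0$. Choose $M_1=M_1(n)$ so large that $a+M_1|x'|^2$ attains its minimum over $Q_0$ at an interior point whenever $|a|\le M$. Divide $Q_0$ into equal cubes of side comparable to $\theta^\beta$. Divide each of these into equal cubic cells of side between $4\theta$ and $8\theta$, and let the $z_j$ be the centers of the cells. Within each cube, number the cells so that consecutive ones share a face, and let $\iota(j)$ be the number given to the cell of $z_j$. Put
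\[
\ell_j(x')=M_1|z_j|^2+2M_1\langle z_j,x'-z_j\rangle+2(M+M_1)\cos\big(\theta^{1+\beta}\iota(j)\big).
\]
Given $a$, consider a cube that contains a minimum point of $a+M_1|x'|^2$. On this cube $|\nabla(a+M_1|x'|^2)|\le C\theta^\beta$. So the numbers $(a+\ell_j)(z_j)$ change by at most $C\theta^{1+\beta}$ from one cell to the next. They are positive when the cosine is at least $\frac12$, and negative when it is at most $-\frac12$. The cube has at least $c\theta^{-d(1-\beta)}$ cells, so the number of sign changes is at least $c\theta^{1+\beta-d(1-\beta)}\ge\theta^{-s}$. At each of them $|(a+\ell_j)(z_j)|\le C\theta^{1+\beta}$ and $|\nabla(a+\ell_j)(z_j)|\le C\theta^\beta$. Taylor's formula completes the proof.
\end{proof}

Fix $\theta=\theta(n,\alpha,\beta,s)$ small, with $\theta^\alpha\le\frac12$. For a word $\ii$ of length $k$ in the indices $j$ put $\rho_\ii=\theta^k$, and define $z_\emptyset=0$ and $z_{\ii j}=z_\ii+\rho_\ii z_j$. Let $S_0\in C_c^\infty(B_1')$ equal $\ell_j$ on each $B'_\theta(z_j)$. Let $D_0\in C^\infty(\R^d)$ be nonnegative, and positive exactly on $B_1'\setminus\bigcup_j\overline{B'_\theta(z_j)}$. For a large constant $\mathsf B$ define
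\[
S=\sum_\ii\rho_\ii^{1+\alpha}S_0\Big(\frac{\cdot-z_\ii}{\rho_\ii}\Big),\qquad D=\sum_\ii\rho_\ii^{1+\alpha}D_0\Big(\frac{\cdot-z_\ii}{\rho_\ii}\Big),\qquad T=S+\mathsf BD .
\]
The terms of generation $k$ have disjoint supports, and their derivatives of order $i$ are $O(\theta^{k(1+\alpha-i)})$. Hence $S,D\in C^{1,\alpha}(\R^d)$. The points that lie in a ball $B'_{\rho_\ii}(z_\ii)$ of every generation form a null set, so $D>0$ a.e.\ in $B_1'$. Moreover
\begin{equation}\label{e:selfsim}
T(z_j+\theta x')=\ell_j(z_j+\theta x')+\theta^{1+\alpha}T(x')\qquad\text{for }x'\in B_1' .
\end{equation}

The Poisson extension $\overline T$ of $T$ is of class $C^{1,\alpha}$ in $\{x_n\ge0\}$. Define harmonic functions $T_\ii$ on this half-space, together with $\omega_\ii(x')=\partial_nT_\ii(x',0)$, by
\begin{align*}
T_\emptyset(x)&=\overline T(x)-x_n\partial_n\overline T(0),\\
\theta^{1+\alpha}T_{\ii j}(x)&=T_\ii(z_j+\theta x',\theta x_n)-\ell_j(z_j+\theta x')-\theta x_n\,\omega_\ii(z_j).
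\end{align*}
By \eqref{e:selfsim}, every $T_\ii$ has trace $T$ on $B_1'$. Also
\[
\omega_\ii(x')=\rho_\ii^{-\alpha}\big(\omega_\emptyset(z_\ii+\rho_\ii x')-\omega_\emptyset(z_\ii)\big),
\]
and the H\"older seminorm of $\nabla T_\ii$ does not depend on $\ii$. Put $\Psi_\ii(x)=\int_0^{|x_n|}T_\ii(x',t)\d t$. Below, $C_{\mathsf B}$ denotes constants that may depend on $\theta$ and $\mathsf B$, but not on $\ii$. In $B_1$ we have
\begin{equation}\label{e:Psi}
\Delta\Psi_\ii=\omega_\ii+2T\delta_\Pi,\qquad\Psi_\ii=0\ \text{ on }\Pi,\qquad|\nabla\Psi_\ii|+|\omega_\ii|\le C_{\mathsf B}.
\end{equation}
With $\bar x=(z_j,0)+\theta y$, the recursion becomes
\begin{equation}\label{e:Psirec}
\theta^{2+\alpha}\Psi_{\ii j}(y)=\Psi_\ii(\bar x)-|\bar x_n|\ell_j(\bar x')-\omega_\ii(z_j)p(\bar x).
\end{equation}
For small $\eta>0$ our data are
\begin{equation}\label{e:data}
f(x)=1-\eta\,\omega_\emptyset(x'),\qquad g=(p-\eta\Psi_\emptyset)^++\eta^2 .
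\end{equation}

\subsection{Passing from one scale to the next}
Let $u$ be the solution in $B_1$ for data $(\A^*,f^*,g^*)$ with
\begin{equation}\label{e:near}
\|\A^*-\Id\|_{C^{0,\alpha}}+\|f^*-f\|_{C^{0,\alpha}}\le\eta^2 .
\end{equation}
Given a word $\ii$ and an affine function $\sigma$ on $\R^d$, set $\rho=\rho_\ii$, $\eps=\eta\rho^\alpha$, $\nu=(-\nabla\sigma,1)$, and
\begin{gather*}
\Phi(x)=\big(z_\ii+\rho x',\ \sigma(z_\ii+\rho x')+\rho x_n\big),\qquad N=\frac{\langle\A^*(\Phi(0))\nu,\nu\rangle}{f^*(\Phi(0))},\\
v=N\rho^{-2}\,u\circ\Phi,\qquad R=\frac{v-p}\eps+\Psi_\ii .
\end{gather*}
We call $(\ii,\sigma)$ an \emph{approximating pair} if
\[
\Phi(B_1)\subset B_1,\qquad|\nabla\sigma|\le2M(\eta-\eps),\qquad\|R\|_{L^2(B_1)}\le1 .
\]

\begin{lemma}\label{l:step}
Let $\mathsf B$ be large, and let $\eta$ be small depending on $\mathsf B$. Assume \eqref{e:near}, and let $(\ii,\sigma)$ be an approximating pair. Then for at least $\theta^{-s}$ indices $j$ there is an approximating pair $(\ii j,\sigma_j)$, whose map is $\Phi\circ\Theta_j$ with
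\begin{equation}\label{e:Theta}
\Theta_j(y)=\big(z_j+\theta y',\ \theta y_n-\eps b_j(z_j+\theta y')\big).
\end{equation}
Here $b_j$ is an affine function with $|b_j(z_j)|\le M$ and $|\nabla b_j|\le M$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples along which $\mathsf B\to\infty$, and $\eta\to0$ so fast that $C_{\mathsf B}\eta\to0$ for each of the constants below. We omit the index of the sequence.

\emph{Step 1: the equation for $R$.} The function $v$ solves $\diw(\widehat\A\nabla v)=F\chi_{\{v>0\}}$ in $B_1$, where, with $J=\rho^{-1}D\Phi$,
\[
\widehat\A=\frac{J^{-1}(\A^*\circ\Phi)J^{-t}}{\langle\A^*(\Phi(0))\nu,\nu\rangle},\qquad F=\frac{f^*\circ\Phi}{f^*(\Phi(0))}=1-\eps\omega_\ii+O(C_{\mathsf B}\eta\eps).
\]
The matrix $\A_0=\widehat\A(0)$ satisfies $(\A_0)_{nn}=1$, $|\A_0-\Id|\le C\eta$ and $\|\widehat\A-\A_0\|_{C^{0,\alpha}}\le C\eta\eps$. Since $v\to p$ in $L^2(B_1)$, interior estimates give $|\nabla v|\le C$ in $B_{3/4}$, and $v\to p$ uniformly there. Let $L_0=\diw(\A_0\nabla\,\cdot\,)$, so that $L_0p=1$, and let $\mu=\eps^{-1}F\chi_{\{v=0\}}\ge0$. By \eqref{e:Psi},
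\[
L_0R=2T\delta_\Pi-\mu+E_0+\diw E_1\quad\text{in }B_{3/4},\qquad|E_0|+|E_1|\le C_{\mathsf B}\eta .
\]
Subtract from $R$ the solution $z\in W_0^{1,2}(B_{3/4})$ of $L_0z=E_0+\diw E_1$, and call the result $\widehat R$. On $\Pi$ we have $R\ge0$. On $\{v=0\}$ we have $R\le C_{\mathsf B}|x_n|-x_n^2/(2\eps)\le C_{\mathsf B}^2\eps$. So there are numbers $t\to0$ such that
\[
L_0\widehat R=2T\delta_\Pi-\mu,\qquad|\widehat R-R|\le t,\qquad\widehat R\ge-t\ \text{ on }\Pi,\qquad\widehat R\le t\ \text{ on }\{v=0\}.
\]

\emph{Step 2: the limit.} The truncation $V=(\widehat R-t)^+-(\widehat R+t)^-$ is nonnegative on $\Pi$ and nonpositive on $\{v=0\}$, and $|V-R|\le2t$. Test the equation with $\zeta^2V$, where $\zeta\in C_c^\infty(B_{3/4})$ equals $1$ on $B_{1/2}$. We get
\begin{equation}\label{e:test}
c\int|\nabla(\zeta V)|^2+2\mathsf B\int_\Pi D\zeta^2V\le C\int|\nabla\zeta|^2V^2+2\|S\|_{L^\infty}\int_\Pi\zeta^2V .
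\end{equation}
By the trace inequality, the left hand side is bounded independently of $\mathsf B$. Along a subsequence, $V$ converges weakly in $W^{1,2}(B_{1/2})$ to some $R_\infty$, and $R\to R_\infty$ in $L^2(B_{1/2})$. Since $\mathsf B\to\infty$ and $D>0$ a.e., the trace of $R_\infty$ on $\Pi$ vanishes. Since $v\to p$ uniformly, $R_\infty$ is harmonic off $\Pi$. So $R_\infty$ satisfies \eqref{e:ab} for some $a$ and $b$.

\emph{Step 3: the new pairs.} Let $j$ be one of the indices that Lemma~\ref{l:cover} provides for this $a$. Let $b_j$ be the first order Taylor polynomial of $b$ at $z_j$, and put
\[
\sigma_j=\sigma-\rho\eps\,b_j\big((\cdot-z_\ii)/\rho\big).
\]
The map of $(\ii j,\sigma_j)$ is $\Phi\circ\Theta_j$, and $\Theta_j(B_1)\subset B_{1/4}$. Also $|\nabla\sigma_j|\le2M(\eta-\eps)+M\eps\le2M(\eta-\theta^\alpha\eps)$.

Let $N_j$ and $R_j$ be the quantities associated with $(\ii j,\sigma_j)$. The vector $\nu$ changes by a horizontal vector of size $O(\eps)$, while the horizontal part of $\A^*\nu$ is $O(\eta)$. The matrix $\A^*$ varies by $O(\eta\eps)$ on $\Phi(B_1)$. So the numerator of $N$ changes by $O(\eta\eps)$. The denominator is multiplied by $F(\Theta_j(0))$. Hence $N_j/N=1+\eps\omega_\ii(z_j)+o(\eps)$. With $\bar x=(z_j,0)+\theta y$ we also have $p(\Theta_jy)=p(\bar x)-\eps\bar x_nb_j(\bar x')+O(\eps^2)$. Inserting $v=p+\eps(R-\Psi_\ii)$ and using \eqref{e:Psirec}, we find
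\begin{align*}
\theta^{2+\alpha}R_j(y)&=\frac1\eps\Big(\frac{N_j}Nv(\Theta_jy)-p(\bar x)\Big)+\theta^{2+\alpha}\Psi_{\ii j}(y)\\
&=R_\infty(\bar x)-\bar x_nb_j(\bar x')-|\bar x_n|\ell_j(\bar x')+o(1)\qquad\text{in }L^2(B_1).
\end{align*}
By \eqref{e:ab} and Lemma~\ref{l:cover}, the limit equals
\[
\bar x_n(b-b_j)-|\bar x_n|(a+\ell_j)+O(\theta^3)=O(\theta^{2+\beta}),
\]
with constants depending only on $n$. Thus $\limsup\|R_j\|_{L^2(B_1)}\le C(n)\theta^{\beta-\alpha}$, which is less than $1$ because $\theta$ was fixed small. So all these pairs are eventually approximating, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:persistent}]
Consider first the data $(\Id,f,g)$ of \eqref{e:data} and the pair $(\emptyset,0)$. Here $N=1$, $v=u$ and $\Delta R=2T\delta_\Pi-\mu$ in $B_1$. For some $t\le C_{\mathsf B}\eta$ we have $0\le R\le t$ on $\partial B_1$, $R\le t$ on $\Lambda_u$, and $R\ge0$ on $\Pi$. So $V=(R-t)^+-(R+t)^-$ belongs to $W_0^{1,2}(B_1)$, and \eqref{e:test} holds in $B_1$ with $\zeta=1$. It shows that $V$ is bounded in $W^{1,2}$ independently of $\mathsf B$, and that $\int_\Pi DV\le C/\mathsf B$. As $D>0$ a.e., it follows that $\int_\Pi V\to0$ when $\mathsf B\to\infty$. Then $V\to0$ in $W^{1,2}$, again by \eqref{e:test}.

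We may therefore fix $\mathsf B$, and then an arbitrarily small $\eta$, so that Lemma~\ref{l:step} applies and $\|R\|_{L^2(B_1)}\le\frac12$. By continuous dependence, there is a neighborhood of $(\Id,f,g)$ on which \eqref{e:near} holds and $(\emptyset,0)$ is an approximating pair. Let $u$ be the solution for data in this neighborhood. Lemma~\ref{l:step} yields an infinite tree of approximating pairs, in which every vertex has $\lceil\theta^{-s}\rceil$ children.

Follow a branch $(\ii_k,\sigma_k)$, with associated $\Phi_k$, $v_k$ and $\eps_k$. The sets $\Phi_k(\overline B_{1/4})$ decrease to a point $x_*$ with $x_*'=\lim z_{\ii_k}$. By \eqref{e:Theta}, the points $y^k=\Phi_k^{-1}(x_*)\in\overline B_{1/4}$ satisfy $|y^k_n|\le\theta|y^{k+1}_n|+2M\eps_k$, so $y_n^k\to0$. Moreover $\|v_k-p\|_{L^2(B_1)}\le C_{\mathsf B}\eps_k\to0$, and the $v_k$ are uniformly Lipschitz in $B_{3/4}$. Hence $v_k(y^k+\cdot)\to p$ uniformly on $B_{1/4}$. It follows that $x_*\in\Gamma_u$, and that $u$ has a blow up at $x_*$ which is positive on both sides of a hyperplane near the origin. By (F3), $x_*\in\Sing(u)$.

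The projection of $\Sing(u)$ to $\R^d$ thus contains all the limits $\lim z_{\ii_k}$ along the tree. Distribute a unit mass on these limits by dividing it equally among the children of each vertex. The balls of generation $k$ are disjoint, have radius $\theta^k$, and carry mass at most $\theta^{ks}$. By the mass distribution principle, $\dim_{\mathcal H}\Sing(u)\ge s$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:threshold}]
Density follows from Theorem~\ref{t:generic} under (P1), and its failure from Theorem~\ref{t:persistent}. To prove openness, let $f_k\to f$ in $C^{0,\alpha}$, and let $x_k$ be singular points of the corresponding solutions $u_k$. Since $\essinf g>0$, a subsequence of the $x_k$ converges to some $x\in\Omega$. We have $u_k\to u$ in $C^1_{\rm loc}$, and $x\in\Gamma_u$ by nondegeneracy \cite[Section 2]{AF}. As $r\to0$, the normalized Weiss energy at scale $r$ tends to a constant $c_n>0$ at singular points, and to $c_n/2$ at regular points. By the Weiss formula of \cite[Section 3]{AF}, the energy of $u_k$ at $x_k$ and scale $r$ is at least $c_n-Cr^\alpha$, with $C$ independent of $k$. This bound passes to the limit, so $x\in\Sing(u)$.
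\end{proof}

\end{document}
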